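\documentclass[reqno,11pt]{amsart}
\usepackage[top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\d{\mathrm{d}}
\def\R{\mathbb{R}}
\def\M{\mathfrak{M}}
\def\Ma{\mathcal{M}^\infty}
\def\u{\mathfrak{u}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\L{\mathcal{L}}
\def\D{\mathbb{D}}
\def\jv{\langle v\rangle}
\def\jw{\langle v_*\rangle}

\begin{document}

\title[Knudsen layers of arbitrary amplitude]{Knudsen layers of arbitrary amplitude: solvability conditions and the sonic barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady hard-sphere Boltzmann equation in a half-space with incoming data, without any smallness assumption. The exponentially decaying layers with a given far-field Maxwellian form a connected analytic manifold. Outside a nowhere dense subset of it, the incoming data obey exactly $0$, $1$, $4$ or $5$ solvability conditions, according to the Mach number. For generic data of any size, the nonnegative layers form manifolds of dimension $5$, $4$, $1$ and $0$ in the four regimes of condensation and evaporation. For such data every sonic evaporation layer decays exactly like $1/x$, and no branch of evaporation layers continues past Mach one. The main tool is a Carleman estimate which is valid up to the wall.
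\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The description of the problem}

The boundary conditions for a vapor in contact with its condensed phase are determined by the Knudsen layer equation
\begin{equation}\label{KL}
\left\{
\begin{aligned}
& v_3\partial_xF=\B(F,F)\,,\quad x>0\,,\ v\in\R^3\,,\\
& F(0,v)|_{v_3>0}=F_b(v)\,,\\
& \lim_{x\to+\infty}F(x,v)=\M(v):=\frac{\rho}{(2\pi T)^{3/2}}\,e^{-\frac{|v-\u|^2}{2T}}\,.
\end{aligned}
\right.
\end{equation}
Here $\rho,T>0$ and $\u\in\R^3$. The far field has sound speed $c_s=\sqrt{5T/3}$ and Mach number $\Ma=\u_3/c_s$. The gas evaporates if $\Ma>0$ and condenses if $\Ma<0$.

We consider hard spheres, so that $\B(f,g)=\B^+(f,g)-f\,\nu[g]$ with
\[
\B^+(f,g)=\frac1{4\pi}\iint_{\R^3\times\mathbb S^2}|v-v_*|f(v')g(v_*')\,\d\sigma\,\d v_*\,,\qquad
\nu[g]=\int_{\R^3}|v-v_*|g(v_*)\,\d v_*\,,
\]
where $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$. The form $\B^+$ is symmetric. Linearizing \eqref{KL} at a function $F(x,v)$ gives the operator
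\[
\A_Fh=v_3\partial_xh+\nu[F]h-K_Fh\,,\qquad K_Fh=2\B^+(F,h)-F\,\nu[h]\,.
\]
Since $\B$ is bilinear, any two solutions of the first equation in \eqref{KL} satisfy
\begin{equation}\label{mid}
\A_{(F+\tilde F)/2}(F-\tilde F)=0\,.
\end{equation}

If $F_b$ is close to $\M$, then \eqref{KL} has a small, rapidly decaying solution exactly when $F_b$ satisfies $n^+$ conditions, with $n^+$ as in Table \ref{tab}. Jiang, Luo, Wu and Yang \cite{JLWY} obtained this for all cutoff kernels and all Mach numbers. The values $\Ma=0,\pm1$ are called degenerate.

\begin{table}[h]
\caption{}\label{tab}
\begin{tabular}{c|c|c}
\textbf{Mach number} & $n^+$ & $5-n^+$\\ \hline
$\Ma<-1$ & $0$ & $5$\\
$-1\le\Ma<0$ & $1$ & $4$\\
$0\le\Ma<1$ & $4$ & $1$\\
$1\le\Ma$ & $5$ & $0$
\end{tabular}
\end{table}

\subsection{The far field as an unknown}

In applications $F_b$ is given, typically as a Maxwellian at rest, and one asks which values of the five parameters $(\rho,\u,T)$ occur. Sone, Aoki and their collaborators answered this numerically, see \cite{BGS,Sone}. The admissible far fields fill an open region for $\Ma<-1$, a hypersurface for $-1<\Ma<0$, and a curve for $0<\Ma\le1$. The curve stops at $\Ma=1$. We call this last phenomenon the sonic barrier.

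The last column of Table \ref{tab} is the usual explanation of this diagram. However, when the Mach number is of order one, $F_b$ is far from $\M$, and the theorems behind Table \ref{tab} do not apply. Our purpose is to prove the count, and to derive the barrier from it, at arbitrary amplitude.

\subsection{Toolbox}

\subsubsection{Notations}
We set
\[
\jv=(1+|v|^2)^{1/2}\,,\qquad w=e^{\jv}\,,\qquad \mu=|v_3|/\jv\le1\,.
\]
For $h=h(x,v)$ we write $\overline h(v)=\sup_x|h(x,v)|$ and $\tau h=h(0,\cdot)|_{v_3>0}$. The constants $c,C>0$ may depend on the function $F$ under consideration.

\subsubsection{Function spaces}
For $k=0,1$ let $E_k=L^1(\jv^kw\,\d v)$, with norm $|\cdot|_k$. Given a weight $\omega(x)>0$, put
\[
\|h\|_{k,\omega}=|\overline{\omega h}|_k\,,\qquad \|h\|=|\overline h|_1\,.
\]
The space of incoming data is $\D=L^1(\{v_3>0\};\mu^{-3/4}\jv w\,\d v)$. It contains the trace of every Maxwellian.

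For $\alpha\ge0$, let $C_\alpha$ be the space of continuous functions $h$ on $[0,\infty)$ such that $e^{\alpha x}h\to0$ at infinity, with norm $\sup e^{\alpha x}|h|$. We use the separable Banach spaces
\[
Y_\alpha=L^1(w\,\d v;C_\alpha)\,,\qquad
X_\alpha=\big\{h:\ \jv h\in Y_\alpha\,,\ v_3\partial_xh\in Y_\alpha\,,\ \tau h\in\D\big\}\,.
\]
A function $F$ is \emph{admissible}, with far field $\M$, if
\[
\jv(F-\M)\in Y_0\qquad\text{and}\qquad \nu[F]\ge c\jv\ \text{ for some }c>0\,.
\]
A \emph{layer} is an admissible $F$ with $\tau F\in\D$ which solves $v_3\partial_xF=\B(F,F)$ for a.e.\ $v$ and all $x$. Sets of layers carry the topology of $\|\cdot\|$ unless otherwise stated. A layer is allowed to change sign. Every nonnegative mild solution with $F\le Ce^{-2|v|}$ that converges to a Maxwellian in $L^1_v$ is a layer, see Remark \ref{Rmk-class}.

\subsection{Main results}

\subsubsection{Linear problem}

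\begin{theorem}\label{Thm-Linear}
For each Maxwellian $\M$ there is $\alpha_0=\alpha_0(\M)>0$ such that the following holds for $0<\alpha\le\alpha_0$ and for every layer $F$ with far field $\M$.
\begin{enumerate}
\item The operator $(\A_F,\tau):X_\alpha\to Y_\alpha\times\D$ is Fredholm of index $-n^+$. It is injective if $F=\M$.
\item The operator $\A_F:X_\alpha\to Y_\alpha$ is onto.
\end{enumerate}
\end{theorem}

\subsubsection{Application to the nonlinear problem}

We first fix the far field.

\begin{theorem}\label{Thm-Manifold}
Let $0<\alpha<\alpha_0(\M)$, and let $\mathcal S$ be the set of layers $F$ with $F-\M\in X_\alpha$. If $\Ma\ne0,\pm1$, this set contains every layer with far field $\M$. For all Mach numbers:
\begin{enumerate}
\item $\mathcal S$ is a connected real-analytic submanifold of $\M+X_\alpha$, and $\tau:\mathcal S\to\D$ is a Fredholm map of index $-n^+$.
\item There is a closed nowhere dense set $\Sigma\subset\mathcal S$, not containing $\M$, with the following property. Every $F\in\mathcal S\setminus\Sigma$ has a neighborhood which $\tau$ maps diffeomorphically onto an analytic submanifold of $\D$ of codimension $n^+$.
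\end{enumerate}
\end{theorem}

The next result describes sonic evaporation for arbitrary data. Let
\[
\L f=\M^{-1/2}(\nu[\M]-K_\M)(\M^{1/2}f)\,,
\]
and let $(\cdot,\cdot)$ be the inner product of $L^2(\R^3)$. When $\Ma=1$, set $\xi=(v-\u)/\sqrt T$ and
\[
\psi=\tfrac13|\xi|^2-\sqrt{\tfrac53}\,\xi_3\,,\qquad
D=\big(\L^{-1}(v_3\psi\sqrt\M),\,v_3\psi\sqrt\M\big)>0\,.
\]

\begin{theorem}\label{Thm-Sonic}
A layer $F$ with $\Ma=1$ is of one of two types. Either it is \emph{fast}, meaning that $F-\M\in X_\alpha$ for some $\alpha>0$, or it is \emph{slow}, meaning that
\begin{equation}\label{tail}
\lim_{x\to+\infty}x\,\big(F(x,\cdot)-\M\big)=\frac{9D}{20\rho c_s}\,\psi\,\M\quad\text{in }E_1\,.
\end{equation}
A slow layer is not a limit of layers with Mach number greater than one.
\end{theorem}

Our main theorem lets the far field vary. Fix $F_0\in\D$ with $F_0>0$ a.e., for instance the Maxwellian of the wall. Let $\mathbb P$ be the space of continuous functions on $\{v_3\ge0\}$ that vanish at infinity, or any separable Banach space continuously and densely embedded in it. Put $\mathcal U=\{\beta\in\mathbb P:\sup|\beta|<1\}$.

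\begin{theorem}\label{Thm-Generic}
There is a residual, hence dense, set of $\beta\in\mathcal U$ for which the layers with incoming data $F_b=(1+\beta)F_0$ have the following properties.
\begin{enumerate}
\item In the four ranges
\[
\Ma<-1\,,\qquad-1<\Ma<0\,,\qquad0<\Ma<1\,,\qquad\Ma>1\,,
\]
they form real-analytic manifolds, possibly empty, of dimension $5$, $4$, $1$ and $0$ respectively. The map $F\mapsto(\rho,\u,T)$ is an immersion on a dense open subset of each manifold. The nonnegative layers form a union of connected components.
\item Every layer with $\Ma=1$ is slow.
\item The layers with $\Ma>1$ are at most countable and accumulate at no layer. In particular, a nonconstant continuous path of layers with data $F_b$ satisfies $\Ma\le1$ throughout.
\end{enumerate}
\end{theorem}

\begin{remark}
For general $F_0$, one cannot replace ``at most countable'' by ``absent''. Indeed, if $F_0=\tau\M$ with $\Ma>1$, there is a supersonic layer for every small $\beta$. This follows from Step 2 of Section \ref{Sec-Linear} and the implicit function theorem.
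\end{remark}

\begin{remark}[What is not proved]
The numerical results suggest that a Maxwellian wall at rest has no supersonic evaporation layer at all. We do not prove this. We neither exclude isolated layers nor show that $\beta=0$ is generic, although Theorems \ref{Thm-Linear}--\ref{Thm-Sonic} apply to that wall. Our theorems describe all the layers that exist, and do not assert existence for prescribed large data. Only hard spheres are treated.
\end{remark}

\subsection{Methodology and novelties}

{\bf (I) The norm.} We take the supremum in $x$ before integrating in $v$, as Maslova does in \cite{Mas}. The weight $w$ is not attached to any Maxwellian, so the far field can vary. Gaussian bounds are recovered, where needed, by a splitting in the spirit of \cite{GMM}.

{\bf (II) The index.} The artificial damping of \cite{UYY,Golse,JLWY} relies on coercivity, which is not available for $\A_F$ when $F-\M$ is large. We show instead that compactness can be lost only at $x=+\infty$, where the coefficients are constant. The index is then computed by deforming $F$ to $\M$.

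{\bf (III) Unique continuation from the wall.} The index alone does not determine the dimension of the solution set. One must also know that an adjoint solution with zero trace vanishes. This is a Cauchy problem in $x$, and it is ill posed because $1/v_3$ is unbounded in both directions. We prove a Carleman estimate for each velocity, with gain $\lambda^{-1/4}$ and loss $\mu^{-3/4}$, and a single collision absorbs the loss. The estimate needs only $\partial_x\nu[F]\in L^1_{\rm loc}$, which holds up to the wall despite the grazing singularity.

{\bf (IV) From the linear to the nonlinear problem.} Translation in $x$ joins every layer to its far field. Analyticity therefore carries nondegeneracy from $\M$ to a dense set of layers. Theorem \ref{Thm-Generic} then follows by transversality. The idea of combining unique continuation with the Sard--Smale theorem is borrowed from the work of Saut and Temam \cite{ST} on the Navier--Stokes equations.

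\subsection{Historical remarks}

Arthur and Cercignani \cite{AC} found the obstruction to supersonic evaporation in a linearized BGK model. For the linearized Boltzmann equation, Bardos, Caflisch and Nicolaenko \cite{BCN} treated $\Ma=0$, and Coron, Golse and Sulem \cite{CGS} proved the classification in Table \ref{tab}. Small nonlinear layers were constructed for hard spheres by Ukai, Yang and Yu \cite{UYY} and, in the degenerate cases, by Golse \cite{Golse}. We refer to \cite{JLWY} for other kernels.

Liu and Yu \cite{LY} analyzed the transitions between the regimes by invariant manifolds near a Maxwellian. The Burgers-type dynamics behind \eqref{tail} appears in their work. Bernhoff and Golse \cite{BG} gave another approach to the transition at $\Ma=0$. Pogan and Zumbrun \cite{PZ} and Nazarov and Zumbrun \cite{NZ} studied local stable manifolds and the decay of possibly large profiles in a Hilbert space setting. Lemma \ref{Lmm-split} and Lemma \ref{Lmm-decay}(1) below are versions of such known results, proved here in our spaces.

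Far from equilibrium, Arkeryd and Nouri \cite{AN} obtained solutions for a truncated collision operator. Entropy inequalities \cite{BGH,STG,BBW} confine the far field to an explicit region. That region has nonempty interior and reaches beyond Mach one, so it gives neither the dimensions nor the barrier. To our knowledge, the conclusions of Theorems \ref{Thm-Manifold} and \ref{Thm-Generic} were previously available only near equilibrium.

\subsection{Organization of the paper}

Section \ref{Sec-Prel} collects preliminary estimates, and Section \ref{Sec-Uniform} proves compactness and decay. Theorem \ref{Thm-Linear} is proved in Section \ref{Sec-Linear}, and Theorems \ref{Thm-Manifold}--\ref{Thm-Generic} in Section \ref{Sec-Nonlinear}. The proof of the Carleman estimate is postponed to Section \ref{Sec-Carleman}.

\section{Preliminaries}\label{Sec-Prel}

\subsection{Properties of the operator $K$}

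For $f\ge0$, let $P_fh=2\B^+(f,h)+f\nu[h]$. Then $|K_Fh|\le P_{\overline F}|h|$.

\begin{lemma}\label{Lmm-K}
Let $f,h\in E_1$.
\begin{enumerate}
\item We have $|\mu^{-3/4}\B^+(f,h)|_0\le16|f|_1|h|_1$ and $|\nu[h]|\le2\jv|h|_1$.
\item The operator $K_f:E_1\to E_0$ is compact. If $f\ge0$, then so is $P_f$, and it has a kernel $p_f(v,v_*)\ge0$. The operators $P_f^R$ with kernels $\min(p_f,R)\mathbf 1_{|v|,|v_*|\le R}$ converge to $P_f$ in norm as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $r=|v-v_*|$. Both $r$ and $\langle v'\rangle$ are at most $\jv+\jw\le2\jv\jw$. This gives the bound on $\nu[h]$. If $\sigma$ is uniformly distributed on $\mathbb S^2$, then $v_3'$ is uniformly distributed on an interval of length $r$. The mean of $|v_3'|^{-3/4}$ is thus at most $8r^{-3/4}$, and
\[
\frac r{4\pi}\int_{\mathbb S^2}(\mu^{-3/4}w)(v')\,\d\sigma\le8r^{1/4}(\jv+\jw)^{3/4}w(v)w(v_*)\le16\jv\jw w(v)w(v_*)\,.
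\]
The weak form of $\B^+$ now gives the first bound.

(2) Suppose first that $f\in C_c$. By Carleman's representation, the kernel of $h\mapsto\B^+(f,h)$ is a positive constant times
\begin{equation}\label{Carl}
\frac1{|v-v_*|}\int_{\Pi(v,v_*)}f\,,
\end{equation}
where $\Pi(v,v_*)$ is the plane through $v$ orthogonal to $v-v_*$. This kernel is continuous off the diagonal, is bounded by $C/|v-v_*|$, and vanishes for $|v|>|v_*|+C$. Divided by $\jw w(v_*)$, it is therefore a continuous function of $v_*$ with values in $E_0$. If $\vartheta$ is the angle between $\sigma$ and $v_*$, the norm of this function is at most
\[
C\int_{\mathbb S^2}e^{-|v_*|(1-\cos(\vartheta/2))}\,\d\sigma\,,
\]
which tends to zero as $|v_*|\to\infty$. The normalized kernel $f(v)|v-v_*|/(\jw w(v_*))$ of $h\mapsto f\nu[h]$ is also continuous in $E_0$ and vanishes at infinity.

The operator norm from $E_1$ to $E_0$ is the supremum over $v_*$ of the $E_0$ norm of the normalized kernel. By (1) and density, the same properties hold for every $f\in E_1$. The normalized kernels thus range over a precompact subset of $E_0$. This implies both the compactness and the convergence of the truncations.
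\end{proof}

We use the following classical facts about $\L$, see \cite[Chapter 7]{CIP} and \cite{BCN,CGS}. The operator $\L$ is symmetric, and its form is bounded on $H=L^2(\jv\d v)$. Its null space is $N=\sqrt\M\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$. Let $f^\perp$ be the $L^2$ projection of $f$ onto $N^\perp$. There is $\alpha_1=\alpha_1(\M)>0$ such that
\begin{equation}\label{gap}
(\L f,f)\ge2\alpha_1\|f^\perp\|_H^2\,,\qquad \nu[\M]\ge3\alpha_1\jv\,.
\end{equation}
By scaling, $\alpha_1$ can be chosen continuous in $(\rho,\u,T)$. Grad's estimate reads
\begin{equation}\label{Grad}
\M^{-1/2}(v)\,p_\M(v,v_*)\,\M^{1/2}(v_*)\le C|v-v_*|^{-1}e^{-c|v-v_*|^2}\,.
\end{equation}
Finally, let $[f,g]=(v_3f,g)$. On $N$ this form has eigenvalues $\u_3-c_s$, $\u_3$ (three times) and $\u_3+c_s$. We split $N=N_+\oplus N_0\oplus N_-$ according to their signs, so that $n^+=\dim(N_+\oplus N_0)$.

\subsection{The transport operator}

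Let $F$ be admissible and $\nu=\nu[F]$. We call a weight $\omega>0$ \emph{moderate} if $\log\omega$ is Lipschitz with constant $\alpha_1$. Put
\[
\Gamma(x,s,v)=\frac1{|v_3|}\exp\Big(-\frac1{|v_3|}\Big|\int_s^x\nu(y,v)\,\d y\Big|\Big)\,,\qquad
US=\begin{cases}\int_0^x\Gamma S\,\d s\,,&v_3>0\,,\\[2pt] \int_x^\infty\Gamma S\,\d s\,,&v_3<0\,.\end{cases}
\]

\begin{lemma}\label{Lmm-U}
Uniformly over moderate weights,
\begin{equation}\label{Green}
\frac{\omega(x)}{\omega(s)}\,\Gamma(x,s,v)\le\frac C{\mu\jv}\,e^{-c|x-s|/\mu}\,.
\end{equation}
If $v_3\partial_xh+\nu h=S$, and $\overline{\omega h}$ and $\overline{\omega S}$ are finite a.e., then
\begin{equation}\label{Duh}
h=US+\mathbf 1_{v_3>0}\,v_3\Gamma(x,0,v)\,\tau h\,,\qquad
\jv\,\overline{\omega h}\le C\big(\overline{\omega S}+\omega(0)\jv|\tau h|\big)\,.
\end{equation}
For $F=\M$ the same holds on the whole line, without the boundary term.
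\end{lemma}

\begin{proof}
We have $\nu\ge2\alpha_1\jv$ outside some interval $[0,R]$, and $\nu\ge c\jv$ inside it. Since $\mu\le1$, this gives \eqref{Green} with $C=e^{\alpha_1R}$. Integration along characteristics gives \eqref{Duh}. The term at infinity vanishes by \eqref{Green}.
\end{proof}

\begin{remark}\label{Rmk-class}
Let $F\ge0$ be a mild solution with $\|F\|<\infty$, $\tau F\in\D$ and $F(x)\to\M$ in $L^1$. Then $F$ is a layer. Indeed, $\int v_3^2F\,\d v$ is a positive constant, so $\nu[F]/\jv$ is continuous and positive on the compact set $[0,\infty]\times(\R^3\cup\{\infty\})$. By dominated convergence in the kernel representation, $\B^+(F,F)\to\nu[\M]\M$ for a.e.\ $v$. Duhamel's formula then gives $F(x,v)\to\M(v)$ for a.e.\ $v$.
\end{remark}

\begin{lemma}\label{Lmm-reg}
Let $F$ be a layer and $P=P_{\overline F}$. Then $\mu^{-3/4}\overline F\in E_1$, and
\begin{equation}\label{P34}
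|\mu^{-3/4}Ph|_0\le C|h|_1\,,\qquad P^*(\mu^{-3/4}w)\le C\jv w\,.
\end{equation}
Moreover, $\nu(\cdot,v)$ is locally absolutely continuous, and $|\partial_x\nu|\le\theta(x)\nu$ for some $\theta\in L^1_{\rm loc}([0,\infty))$.
\end{lemma}

\begin{proof}
By \eqref{Duh}, $\jv\overline F\le C\B^+(\overline F,\overline F)+C\jv|\tau F|$. Lemma \ref{Lmm-K}(1) gives $\mu^{-3/4}\overline F\in E_1$, and then the first bound in \eqref{P34}. The second bound is its dual.

Fix $\ell,\delta>0$, and set
\[
d=\delta^{-1}\big(F(\cdot+\delta)-F\big)\,,\qquad V(v)=\int_0^\ell|d|\,\d x\,,\qquad Q=\overline{\B(F,F)}\,.
\]
Then $V\in E_1$ and $Q\in E_0$. The equation gives $|v_3d|\le Q$, so that $\jv V\le\ell Q/\mu$. By \eqref{mid} we also have $v_3\partial_x|d|+c\jv|d|\le P|d|$, so that $c\jv V\le PV+Q$. Use the first bound where $\mu\ge\eta$, and the second one together with \eqref{P34} where $\mu<\eta$. This yields
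\[
|V|_1\le C\eta^{3/4}|V|_1+C(1+\ell/\eta)|Q|_0\,.
\]
For small $\eta$ we obtain a bound on $|V|_1$ independent of $\delta$. By Fatou's lemma, $\int_0^\ell|\partial_xF|_1\,\d x<\infty$. We take $\theta=C|\partial_xF|_1$.
\end{proof}

\begin{lemma}[Carleman estimate]\label{Lmm-Carleman}
Let $F$ be a layer and $\ell>0$. There are a constant $C$ and a strictly increasing function $\phi\in C^1([0,\ell])$ such that
\[
\sup_{[0,\ell]}e^{-\lambda\phi}|y|\le\frac{C}{\lambda^{1/4}\mu^{3/4}\jv}\,\sup_{[0,\ell]}e^{-\lambda\phi}\,|{-v_3y'}+\nu(\cdot,v)y|
\]
for all $\lambda\ge1$, all $v$ with $v_3\ne0$, and all Lipschitz $y$ with $y(0)=y(\ell)=0$.
\end{lemma}

This lemma is proved in Section \ref{Sec-Carleman}.

\subsection{The far-field equation}

In this subsection $I$ is either $\R$ or $[0,\infty)$.

\begin{lemma}\label{Lmm-Gauss}
Let $\A_\M h=0$ on $I$, with $\tau h=0$ if $I=[0,\infty)$. If $\|h\|_{1,\omega}<\infty$ for a moderate weight $\omega$, then $\omega|h|\le C\jv^{-3}\sqrt\M$.
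\end{lemma}

\begin{proof}
By \eqref{Duh}, the function $m=\overline{\omega h}$ satisfies
\[
m\le T_Rm+C_R\mathbf 1_{|v|\le R}\,,\qquad T_R=C\jv^{-1}(P_\M-P_\M^R)\ge0\,.
\]
By Lemma \ref{Lmm-K}, $T_R\to0$ in operator norm on $E_1$. The same holds in the norm $\sup\jv^3\M^{-1/2}|\cdot|$, by \eqref{Grad}. Indeed, for large $|v|$ the factor $\jv^{-1}$ is small. For bounded $v$, the kernel of $T_R$ is supported where $|v-v_*|\le C/R$ or $|v_*|\ge cR$.

Choose $R$ so that both operator norms are at most $1/2$. Iteration gives $m\le C_R\sum_{k\ge0}T_R^k\mathbf 1_{|v|\le R}$, which is the required bound.
\end{proof}

Since $v_3N_0\perp N$, we may define
\[
Z=N\oplus\L^{-1}(v_3N_0)\subset H\,,\qquad W=\{g\in H:[g,Z]=0\}\,,
\]
and a map $J:Z\to N_0$ by $\L z=v_3Jz$. From $[z,Jz]=(z,\L z)$ we see that, for $z\in Z$,
\begin{equation}\label{rad}
[z,N_0]=0\ \Longrightarrow\ z\in N\,,\qquad\qquad[z,N]=0\ \Longrightarrow\ z\in N_0\,.
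\end{equation}
If $0\ne z\in N_0$, then $[z,\L^{-1}(v_3z)]>0$. Hence $[\cdot,\cdot]$ is nondegenerate on $Z$, and $H=Z\oplus W$. The closed subspace $W$ meets the finite-dimensional space $N$ only at $0$. By \eqref{gap}, there is therefore $\alpha_0\in(0,\alpha_1]$ such that
\begin{equation}\label{gapW}
(\L g,g)\ge2\alpha_0\|g\|_H^2\qquad\text{for }g\in W\,.
\end{equation}
This is the constant in Theorem \ref{Thm-Linear}.

\begin{lemma}\label{Lmm-split}
Let $\varsigma=\pm1$, and let $\varsigma v_3\partial_xf+\L f=0$ on $I$, with $|f|\le Ce^{\alpha_0|x|}\jv^{-3}$. Write $f=z+g$ with $z(x)\in Z$ and $g(x)\in W$, and put $e(x)=\varsigma[g,g]$. Then $z$ is affine in $x$, and
\[
e\ge0\,,\qquad e'=-2(\L g,g)\,.
\]
Moreover, $g\equiv0$ if $I=\R$, or if $I=[0,\infty)$ and $e(0)=0$.
\end{lemma}

\begin{proof}
For $\zeta\in Z$ we have $\varsigma[z,\zeta]'=-(f,\L\zeta)=-[z,J\zeta]=-[Jz,\zeta]$. Thus $\varsigma z'=-Jz$. It follows that $z$ solves the equation, and that it is affine because $J^2=0$. Subtracting the energy identities for $f$ and $z$, and using $(\L z,g)=0$, we get
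\[
e'=-2(\L g,g)\le-4\alpha_0|e|\,.
\]
On the other hand, $|e|\le Ce^{2\alpha_0|x|}$. A negative value of $e$ would violate this bound as $x\to+\infty$. If $I=\R$, a positive value would violate it as $x\to-\infty$. In both of the stated cases $e\equiv0$, and so $g\equiv0$ by \eqref{gapW}.
\end{proof}

\section{Uniform estimates}\label{Sec-Uniform}

\subsection{Compactness up to translation}

\begin{lemma}\label{Lmm-comp}
Let $F$ be admissible and let $\omega_n$ be moderate weights. Suppose that
\[
\sup_n\|h_n\|_{1,\omega_n}<\infty\,,\qquad\|\A_Fh_n\|_{0,\omega_n}+\omega_n(0)|\tau h_n|_1\to0\,.
\]
\begin{enumerate}
\item Let either $x_n\equiv0$ or $x_n\to\infty$. Along a subsequence, and locally uniformly in $x$,
\[
\frac{\omega_n(x_n+x)}{\omega_n(x_n)}\to\omega(x)\,,\qquad\omega_n(x_n)h_n(x_n+x)\to h(x)\ \text{ in }E_1\,.
\]
If $x_n\to\infty$, then $\A_\M h=0$ on $\R$ and $\omega|h|\le C\jv^{-3}\sqrt\M$.
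\item If $\inf_n\|h_n\|_{1,\omega_n}>0$, the points $x_n$ and the subsequence can be chosen so that $h\not\equiv0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The weights converge by the Arzel\`a--Ascoli theorem. Let $m_n=\overline{\omega_nh_n}$ and $P=P_{\overline F}$. By \eqref{Duh}, there are $r_n\to0$ in $E_0$ such that
\begin{equation}\label{mn}
\jv m_n\le C\,\overline{\omega_nK_Fh_n}+r_n\le CPm_n+r_n\,.
\end{equation}
Since $P$ is compact, the right side converges in $E_0$ along a subsequence. Along a further subsequence, $m_n\le m$ for a fixed $m\in E_1$.

Put $\tilde h_n=\omega_n(x_n)h_n(x_n+\cdot)$, so that $|\tilde h_n|\le e^{\alpha_1|x|}m$. The equation gives
\[
|\mathbf 1_{\mu\ge\eta}\partial_x\tilde h_n(x)|_1\le C\eta^{-1}e^{\alpha_1|x|}\,,
\]
while $|\mathbf 1_{\mu<\eta}m|_1\to0$ as $\eta\to0$. Hence the $\tilde h_n$ are locally equicontinuous with values in $E_1$. Dominated sequences are weakly precompact in $E_1$. By a diagonal argument we may therefore assume that $\tilde h_n(x)\rightharpoonup h(x)$ for every $x$. The limit satisfies $\omega|h|\le m$.

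Let $F_\infty=F$ if $x_n\equiv0$, and $F_\infty=\M$ otherwise. By Lemma \ref{Lmm-K},
\[
K_{F(x_n+s)}\tilde h_n(s)\to K_{F_\infty(s)}h(s)\quad\text{strongly in }E_0\text{, for every }s\,.
\]
Insert this into Duhamel's formula \eqref{Duh} for $\tilde h_n$. On $\{\mu\ge\eta\}$, the bound \eqref{Green} allows dominated convergence in $s$. On $\{\mu<\eta\}$ we use the majorant $m$. It follows that $\tilde h_n(x)\to h(x)$ strongly in $E_1$, and that $h$ satisfies the integral form of $\A_{F_\infty}h=0$. Equicontinuity makes the convergence locally uniform. The Gaussian bound comes from Lemma \ref{Lmm-Gauss}.

(2) We have
\[
\overline{\omega_nK_Fh_n}\le(P-P^R)m_n+R\,\mathbf 1_{|v|\le R}\sup_x\omega_n(x)|h_n(x)|_1\,.
\]
For large $R$ the first term can be absorbed in \eqref{mn}. Hence, for large $n$, there are points $y_n$ with $\omega_n(y_n)|h_n(y_n)|_1\ge c$. If $(y_n)$ is unbounded, take $x_n=y_n$ along a subsequence. Otherwise take $x_n=0$.
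\end{proof}

\subsection{Decay of layers}

\begin{lemma}\label{Lmm-decay}
Let $F$ be a layer with far field $\M$, and let $\alpha_0,\alpha_1$ be the constants of $\M$.
\begin{enumerate}
\item If $\Ma\ne0,\pm1$, there is $C$ such that every layer $\tilde F$ close to $F$, with far field $\tilde\M$, satisfies $\|\tilde F-\tilde\M\|_{1,e^{\alpha_0x}}\le C$.
\item If $\Ma>1$, then $\|F-\M\|_{1,e^{\alpha_1x}}<\infty$.
\item If $\Ma=1$ and $F$ is a limit of layers with Mach number greater than one, then $F$ is fast.
\end{enumerate}
\end{lemma}

\begin{proof}
The three statements share one construction. Let $F_n\to F$ be layers with far fields $\M_n$, and put $G_n=F_n-\M_n$. Suppose that $\omega_n$ are moderate weights with $\omega_n(0)=1$, and that the numbers $\lambda_n=\|G_n\|_{1,\omega_n}$ are finite and tend to infinity. By \eqref{mid} and Lemma \ref{Lmm-K}(1), Lemma \ref{Lmm-comp} applies to $G_n/\lambda_n$ and the admissible function $(F+\M)/2$. The limit for $x_n\equiv0$ is zero. We therefore obtain a nonzero solution $f=h/\sqrt\M$ of
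\[
v_3\partial_xf+\L f=0\ \text{ on }\R\,,\qquad\omega|f|\le C\jv^{-3}\,.
\]
The fluxes of mass, momentum and energy of $G_n$ are constant and vanish at infinity. Hence $[f,N]=0$.

(1) If the statement fails, monotone convergence lets us carry out the construction with $\omega_n=e^{\alpha_0\min(x,k_n)}$ for suitable $k_n$. Lemma \ref{Lmm-split} gives $f(x)\in Z$. By \eqref{rad}, $f(x)\in N_0=\{0\}$, a contradiction.

(2) If the statement fails, take $F_n=F$ and $\omega_n=e^{\alpha_1\min(x,n)}$. Then $f(x)\in W$. Moreover, $\|f(x)\|_H$ is bounded as $x\to+\infty$ and is $O(e^{\alpha_1|x|})$ as $x\to-\infty$. Lemma \ref{Lmm-split}, applied on half-lines, gives $e=[f,f]\ge0$. Write $f=q+f^\perp$ with $q\in N$. Since $[f,q]=0$ and $N=N_+$, the bound \eqref{gap} gives
\[
e=[f^\perp,f^\perp]-[q,q]\le\|f^\perp\|_H^2\le-\frac{e'}{4\alpha_1}\,.
\]
The growth bound at $-\infty$ forces $e\equiv0$. Then $f\equiv0$, a contradiction.

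(3) Let $F_n\to F$ be supersonic. By (2) and the continuity of $\alpha_1$, there is $\alpha\in(0,\alpha_0]$ such that $\|G_n\|_{1,e^{\alpha x}}<\infty$ for all $n$. Suppose these norms are unbounded. By Lemma \ref{Lmm-split}, the construction then produces a nonzero affine function $f$ with $\|f(x)\|_H\le Ce^{-\alpha x}$, which is impossible. So the norms are bounded, and Fatou's lemma gives $\|F-\M\|_{1,e^{\alpha x}}<\infty$. By the equation, $F-\M\in X_{\alpha/2}$.
\end{proof}

\section{Linear problem: Proof of Theorem \ref{Thm-Linear}}\label{Sec-Linear}

Throughout this section $0<\alpha\le\alpha_0$.

\subsection{The adjoint equation}

\begin{lemma}\label{Lmm-adj}
Let $F$ be a layer, and let $(\Phi,b)\in Y_\alpha^*\times\D^*$ vanish on the range of $(\A_F,\tau)$. Then $\Phi(S)=\iint\varphi S\,\d x\,\d v$ for a function $\varphi$ such that
\begin{equation}\label{adj}
-v_3\partial_x\varphi+\nu\varphi=K_F^*\varphi\,,\qquad|\varphi|\le Ce^{\alpha x}w\,.
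\end{equation}
Moreover, $\varphi(0,v)=0$ for $v_3<0$, and $b(v)=v_3\varphi(0,v)$ for $v_3>0$.
\end{lemma}

\begin{proof}
The functional $\Psi=\Phi\circ K_F$ is bounded on $L^1(\jv w\,\d v;C_\alpha)$. Since $C_\alpha$ is separable, $\Psi$ is given by a weak-$*$ measurable family of measures $\Psi_v$ on $[0,\infty)$ with $\int e^{-\alpha x}\,\d|\Psi_v|\le C\jv w$. Testing with $h=US$ gives $\Phi(S)=\Psi(US)$. Hence $\Phi$ is represented by the function
\begin{equation}\label{phi}
\varphi(s,v)=\int_{[s,\infty)}\Gamma(x,s,v)\,\d\Psi_v(x)\ \ (v_3>0)\,,\qquad
\varphi(s,v)=\int_{[0,s]}\Gamma(x,s,v)\,\d\Psi_v(x)\ \ (v_3<0)\,.
\end{equation}
By \eqref{Green}, $\|e^{-\alpha x}\varphi\|_{L^1_x}\le Cw$. Fubini's theorem now shows that $\Psi_v$ has the density $K_F^*\varphi$. This proves the equation in \eqref{adj} and the condition for $v_3<0$. Testing with $h=\mathbf 1_{v_3>0}v_3\Gamma(x,0,v)h_b$, for $h_b\in\D$, identifies $b$.

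It remains to prove the pointwise bound. Let $(p,q)$ be $(1,2)$ or $(2,\infty)$, and suppose that $\|e^{-\alpha x}K_F^*\varphi\|_{L^p_x}\le C\jv w$. By \eqref{phi}, \eqref{Green} and Young's inequality, $\|e^{-\alpha x}\varphi\|_{L^q_x}\le C\mu^{-1/2}w$. Minkowski's inequality and \eqref{P34} then give $\|e^{-\alpha x}K_F^*\varphi\|_{L^q_x}\le C\jv w$. Starting from $p=1$, two steps give this bound with $q=\infty$. One more use of \eqref{phi} completes the proof.
\end{proof}

\begin{lemma}[Unique continuation from the wall]\label{Lmm-UC}
If $F$ is a layer, $\varphi$ satisfies \eqref{adj}, and $\varphi(0,\cdot)=0$ on $\R^3$, then $\varphi\equiv0$.
\end{lemma}

\begin{proof}
Fix $\ell>1$ and a smooth function $\zeta(x)$ with $\zeta=1$ on $[0,\ell-1]$ and $\zeta(\ell)=0$. Then $y=\zeta\varphi$ vanishes at $0$ and $\ell$, and
\[
-v_3\partial_xy+\nu y=K_F^*y-v_3\zeta'\varphi\,.
\]
With $\phi$ from Lemma \ref{Lmm-Carleman}, let $A_\lambda$ be the essential supremum of $\mu^{3/4}w^{-1}e^{-\lambda\phi}|y|$ on $[0,\ell]\times\R^3$. It is finite by \eqref{adj}. By \eqref{P34},
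\[
e^{-\lambda\phi}\,|K_F^*y-v_3\zeta'\varphi|\le C\jv w\,\big(A_\lambda+e^{-\lambda\phi(\ell-1)}\big)\,.
\]
Lemma \ref{Lmm-Carleman} now gives $A_\lambda\le C\lambda^{-1/4}(A_\lambda+e^{-\lambda\phi(\ell-1)})$. Thus $A_\lambda\le e^{-\lambda\phi(\ell-1)}$ for large $\lambda$. Letting $\lambda\to\infty$, we find that $\varphi=0$ for $x<\ell-1$. Since $\ell$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{Thm-Linear}}

{\bf Step 1. Closed range and finite-dimensional kernel.} In this step $F$ is any admissible function. Choose a sequence of functionals $\ell_j(h)=\int c_j(v)h(y_j,v)\,\d v$, with $c_j\in C_c$, which separates continuous functions from $[0,\infty)$ to $E_1$. We claim that, for some $k$ and $C$,
\[
\|h\|_{1,e^{\alpha x}}\le C\Big(\|\A_Fh\|_{Y_\alpha}+|\tau h|_1+\sum_{j\le k}|\ell_j(h)|\Big)\qquad\text{for all }h\in X_\alpha\,.
\]
Otherwise there are $h_n$ of norm one which satisfy the hypotheses of Lemma \ref{Lmm-comp} with $\omega_n=e^{\alpha x}$, and $\ell_j(h_n)\to0$ for each $j$. A limit with $x_n\equiv0$ is annihilated by all the $\ell_j$, so it is zero. A limit with $x_n\to\infty$ is affine by Lemma \ref{Lmm-split} and is $O(e^{-\alpha x})$, so it is zero as well. This contradicts Lemma \ref{Lmm-comp}(2).

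The equation controls $v_3\partial_xh$. The claim therefore shows that $(\A_F,\tau)$ has closed range and finite-dimensional kernel.

{\bf Step 2. The index at $F=\M$.} We show that
\[
X_\alpha\times(N_+\oplus N_0)\to Y_\alpha\times\D\,,\qquad(h,q)\mapsto\big(\A_\M h,\ \tau(h+q\sqrt\M)\big)
\]
is bijective. This implies that $(\A_\M,\tau)$ is injective with index $-n^+$.

Let $(h,q)$ be in the kernel, and put $f=h/\sqrt\M+q$. By Lemma \ref{Lmm-Gauss} with $\omega=1$, Lemma \ref{Lmm-split} applies to $f$. Since $f\to q$ at infinity, $z\equiv q$. Since $\tau f=0$,
\[
0\ge[f(0),f(0)]=[q,q]+e(0)\ge e(0)\ge0\,.
\]
Hence $f\equiv q$. As $q$ vanishes for $v_3>0$, we get $q=0$ and $h=0$.

The range is closed by Step 1. Let $(\Phi,b)$ vanish on it, and let $\varphi$ be as in Lemma \ref{Lmm-adj}. Lemma \ref{Lmm-split} applies to $f=\sqrt\M\varphi$ with $\varsigma=-1$. For $q\in N_+\oplus N_0$ we have
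\[
[z(0),q]=[f(0),q]=\int_{v_3>0}b\,q\sqrt\M\,\d v=0\,.
\]
By \eqref{rad}, $z(0)\in N_0\oplus N_-$, and so $z$ is constant. Since $f(0,v)=0$ for $v_3<0$,
\[
0\le[f(0),f(0)]=[z,z]-e(0)\le-e(0)\le0\,.
\]
Hence $f\equiv z$, and again $z=0$. Thus $(\Phi,b)=0$, and the map is onto.

{\bf Step 3. The index for any layer.} The functions $F_t=(1-t)\M+tF$, $0\le t\le1$, are admissible. By Step 1, the operators $(\A_{F_t},\tau)$ form a norm-continuous path of semi-Fredholm operators. The index is constant along such a path \cite[Chapter IV, \S5]{Kato}. This proves (1).

{\bf Step 4. Surjectivity.} By (1), the range of $\A_F$ has finite codimension, so it is closed. Let $\Phi$ vanish on it. Lemma \ref{Lmm-adj}, applied with $b=0$, gives $\varphi(0,\cdot)=0$. By Lemma \ref{Lmm-UC}, $\Phi=0$. This proves (2). \qed

\section{Nonlinear problem: Proofs of Theorems \ref{Thm-Manifold}--\ref{Thm-Generic}}\label{Sec-Nonlinear}

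\subsection{Proof of Theorem \ref{Thm-Manifold}}

The first assertion follows from Lemma \ref{Lmm-decay}(1).

The map $F\mapsto v_3\partial_xF-\B(F,F)$ is a quadratic polynomial from $\M+X_\alpha$ to $Y_\alpha$, and admissibility is an open condition. At $F\in\mathcal S$ its derivative $\A_F$ is onto. The restriction of $\A_F$ to $\ker\tau$ is Fredholm, so $\A_F$ has a bounded right inverse. By the implicit function theorem, $\mathcal S$ is an analytic submanifold with tangent space $\ker\A_F$. Because $\A_F$ is onto, $\tau|_{\ker\A_F}$ and $(\A_F,\tau)$ have the same kernel and isomorphic cokernels. Hence $\tau:\mathcal S\to\D$ has index $-n^+$.

For $F\in\mathcal S$, the translates $F(\cdot+s)$, $s\ge0$, lie in $\mathcal S$. They depend continuously on $s$ and tend to $\M$ as $s\to\infty$. This follows from dominated convergence, where Lemma \ref{Lmm-reg} controls the traces. Thus $\mathcal S$ is connected.

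Let $\Sigma$ be the set of $F\in\mathcal S$ at which $(\A_F,\tau)$ is not injective. Near any layer, the Lyapunov--Schmidt reduction identifies this kernel with that of a finite matrix $B(F)$ which depends analytically on $F$. So $\Sigma$ is locally the zero set of the analytic function
\begin{equation}\label{Delta}
\Delta(F)=\det\big(B(F)^{\mathsf T}B(F)\big)\,.
\end{equation}
By the identity theorem, the interior of $\Sigma$ is closed in $\mathcal S$. Since $\mathcal S$ is connected and $\M\notin\Sigma$, this interior is empty. Outside $\Sigma$, the differential of $\tau$ is injective, with closed range of codimension $n^+$. The immersion theorem gives (2). \qed

\subsection{Proof of Theorem \ref{Thm-Sonic}}

The last assertion is Lemma \ref{Lmm-decay}(3). To prove the alternative, put $G=F-\M$ and $\alpha=\alpha_0$. Here $N_0=\R\,\psi\sqrt\M$.

{\bf Step 1. The slow variable.} The operator $\nu[\M]-K_\M:E_1\to E_0$ is Fredholm by Lemma \ref{Lmm-K}. Its kernel is $N\sqrt\M$, by Lemma \ref{Lmm-Gauss}. The functional $h\mapsto\int v_3\psi h\,\d v$ vanishes on this kernel. Hence there is a function $\chi$ with $|\chi|\le Cw$ such that
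\[
\int\chi\,(\nu[\M]-K_\M)h\,\d v=\int v_3\psi h\,\d v\qquad\text{for all }h\in E_1\,.
\]
In particular, $\int v_3\chi\psi\M\,\d v=D$. Let $a(x)=\int v_3\chi G\,\d v$, which tends to zero at infinity. The conserved fluxes of $G$ vanish, so
\begin{equation}\label{aprime}
a'=\int\chi\,\B(G,G)\,\d v\,.
\end{equation}
Expanding $\B(e^{t\psi}\M,e^{t\psi}\M)=0$ in $t$ gives $2\B(\psi\M,\psi\M)=(\nu[\M]-K_\M)(\psi^2\M)$. Therefore
\begin{equation}\label{gnl}
\int\chi\,\B(\psi\M,\psi\M)\,\d v=\frac12\int v_3\psi^3\M\,\d v=\frac{\rho c_s}2\Big(\frac{110}9-\frac{50}3\Big)=-\frac{20}9\rho c_s\,.
\end{equation}

{\bf Step 2. The slow variable controls the layer.} For $y\ge0$, define
\[
\omega_y(x)=e^{-\alpha(y-x)_+}\,,\qquad A(y)=\max\Big\{e^{-\alpha y},\ \sup_x\omega_y(x)|a(x)|\Big\}\,.
\]
Then $A$ is nonincreasing and $e^{\alpha y}A(y)$ is nondecreasing. We claim that
\begin{equation}\label{loc}
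\|G\|_{1,\omega_y}\le CA(y)\,.
\end{equation}
If not, there are $y_n$ such that $\|G\|_{1,\omega_{y_n}}/A(y_n)\to\infty$. Apply Lemma \ref{Lmm-comp} to $G/\|G\|_{1,\omega_{y_n}}$, with the admissible function $(F+\M)/2$. The limit for $x_n\equiv0$ is zero. By Lemma \ref{Lmm-split} and \eqref{rad}, a limit $h$ for $x_n\to\infty$ is a multiple of $\psi\M$. It also satisfies $\int v_3\chi h\,\d v=0$, so it is zero. This contradiction proves \eqref{loc}.

If $e^{\alpha y}A(y)$ is bounded, then \eqref{loc} gives $\|G\|_{1,e^{\alpha x}}<\infty$, and $F$ is fast.

{\bf Step 3. The slow case.} Suppose now that $e^{\alpha y}A(y)\to\infty$. Call $y$ \emph{good} if $|a(y)|\ge A(y)/2$. Given good points $y_n\to\infty$, apply Lemma \ref{Lmm-comp}(1) to $G/a(y_n)$, with weights $\omega_{y_n}$ and $x_n=y_n$. As in Step 2, every limit is a multiple of $\psi\M$, and now $\int v_3\chi h\,\d v=1$. Together with \eqref{aprime} and \eqref{gnl}, this shows that
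\begin{equation}\label{ric}
\frac{G(y)}{a(y)}\to\frac{\psi\M}D\ \text{ in }E_1\,,\qquad\frac{a'(y)}{a(y)^2}\to-\kappa\,,\qquad\kappa=\frac{20\rho c_s}{9D^2}\,,
\end{equation}
as $y\to\infty$ through good points. In particular, $0<|a'|\le\frac\alpha2|a|$ at all large good points.

For large $y$, the supremum in $A(y)$ cannot be attained at a point $x>y$. Such a point would be good, and $a'$ would vanish there. Hence
\[
e^{\alpha y}A(y)=\max_{x\le y}e^{\alpha x}|a(x)|\qquad\text{for large }y\,.
\]
This running maximum is unbounded, so $|a(y_0)|=A(y_0)$ for some large $y_0$. At large good points $e^{\alpha y}|a(y)|$ is increasing. By continuity, it equals its running maximum for all $y\ge y_0$. Thus every $y\ge y_0$ is good. Now \eqref{ric} gives $(1/a)'\to\kappa$, so $ya(y)\to1/\kappa$, and \eqref{tail} follows. \qed

\subsection{Positivity}

\begin{lemma}\label{Lmm-pos}
If $F\ge0$ is a layer, then every layer close to $F$ with nonnegative incoming data is nonnegative.
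\end{lemma}

\begin{proof}
For a.e.\ $v$, the function $\B^+(F,F)(\cdot,v)$ is nonnegative and has a positive limit. By \eqref{Duh}, $\underline F=\inf_xF$ is then positive a.e.\ on $\{v_3<0\}$. Almost every plane $\Pi(v,v_*)$ meets this half-space. By \eqref{Carl},
\[
m:=\inf_x\B^+(F,F)\ge\B^+(\underline F,\underline F)>0\quad\text{a.e.\ on }\R^3\,.
\]
Let $F_n\to F$ be layers with $\tau F_n\ge0$, and write $F_n=F_n^+-F_n^-$. Suppose that $\delta_n=\|F_n^-\|>0$ for all $n$. We have $\delta_n\to0$, and $m_n:=\inf_x\B^+(F_n^+,F_n^+)\to m$ in $E_0$. Since $\B^+(F_n,F_n)\ge m_n-2\B^+(\overline{F_n},\overline{F_n^-})$, Duhamel's formula gives
\[
c\jv\,\overline{F_n^-}/\delta_n\le\Big(2\B^+\big(\overline{F_n},\overline{F_n^-}/\delta_n\big)-m_n/\delta_n\Big)_+\,.
\]
Along a subsequence, the first term in the bracket converges in $E_0$ by Lemma \ref{Lmm-K}, while $m_n/\delta_n\to\infty$ a.e. The right side thus tends to zero in $E_0$. The left side has norm $c$, which is a contradiction.
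\end{proof}

\subsection{Proof of Theorem \ref{Thm-Generic}}

We use two standard results. By the Sard--Smale theorem \cite{Smale}, the regular values of a smooth Fredholm map between separable Banach manifolds form a residual set. By the Kuratowski--Ulam theorem \cite{Ox}, a nowhere dense subset of a product of two separable metric spaces has nowhere dense sections over a residual set of base points.

{\bf Step 1. The manifold of all layers.} Let $\mathcal Z$ be the set of pairs $(F,\beta)$, where $\beta\in\mathcal U$ and $F$ is a layer with data $(1+\beta)F_0$ and $\Ma\ne0,\pm1$. It is a separable metric space. Fix $(F,\beta)\in\mathcal Z$, with far field $\M$, and let $\alpha=\alpha_0(\M)/2$. For $\tilde F=\tilde\M+G$ with $G\in X_\alpha$, define
\[
\mathcal G(\tilde\M,G,\tilde\beta)=\big(v_3\partial_xG-\B(\tilde F,\tilde F),\ \tau\tilde F-(1+\tilde\beta)F_0\big)\in Y_\alpha\times\D\,.
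\]
This map is analytic in $G$, $\tilde\beta$ and the five parameters of $\tilde\M$. We have
\[
\|G\|_{1,e^{\alpha x}}^2\le\|G\|\,\|G\|_{1,e^{\alpha_0x}}\,.
\]
By this inequality, Lemma \ref{Lmm-decay}(1) and the equation, $\mathcal Z$ and $\mathcal G^{-1}(0)$ coincide near our point and have the same topology there.

The derivative of $\mathcal G$ with respect to $G$ is $(\A_F,\tau)$. By Theorem \ref{Thm-Linear}, its cokernel is finite-dimensional and is spanned by the image of $\{0\}\times\D$. Since $F_0>0$, the subspace $F_0\mathbb P$ is dense in $\D$, so $\{0\}\times F_0\mathbb P$ spans the cokernel too. The full derivative of $\mathcal G$ thus has a bounded right inverse. Consequently a connected neighborhood $\mathcal V$ of $(F,\beta)$ in $\mathcal Z$ is an analytic manifold, and the projection $\pi:\mathcal V\to\mathcal U$ is Fredholm of index $5-n^+$.

Countably many such neighborhoods cover $\mathcal Z$. By the Sard--Smale theorem, a residual set of $\beta$ consists of regular values for all of them. For these $\beta$, the layers form analytic manifolds of dimension $5-n^+$. By Lemma \ref{Lmm-pos}, the nonnegative ones form an open and closed subset.

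{\bf Step 2. The far-field map.} A tangent vector to a regular fiber of $\pi$ which does not move the far field lies in $\ker(\A_{\tilde F},\tau)$. The far-field map is therefore an immersion wherever $\Delta\ne0$. Here $\Delta$ is the function \eqref{Delta}, which is defined and analytic on $\mathcal V$ if $\mathcal V$ is small.

We claim that $\Delta\not\equiv0$ on $\mathcal V$. Let $\mathcal R=\tau(\ker\A_F)$, and choose a finite-dimensional complement $\mathcal R'\subset F_0\mathbb P$ of $\mathcal R$ in $\D$. Projection along $\mathcal R'$ shows that $\mathcal R\cap F_0\mathbb P$ is dense in $\mathcal R$. Near $F$, the manifold $\mathcal S$ has analytic coordinates $(k,r)\in\ker(\A_F,\tau)\times\mathcal R$ in which
\[
\tau\tilde F-\tau F-r\in\mathcal R'\,.
\]
If $r\in\mathcal R\cap F_0\mathbb P$, the curve $t\mapsto(tk,tr)$ lies in $\mathcal V$ for small $t$. If $\Delta$ vanished on $\mathcal V$, each homogeneous Taylor polynomial of $\Delta|_{\mathcal S}$ at $F$ would vanish on a dense set. Then $\Sigma$ would contain a neighborhood of $F$, contrary to Theorem \ref{Thm-Manifold}.

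It follows that $\{\Delta=0\}$ is nowhere dense in $\mathcal V$. The regular points of $\pi$ are covered by countably many charts in which $\pi$ is the projection of a product. The Kuratowski--Ulam theorem now completes the proof of (1).

{\bf Step 3. Fast sonic layers.} Fix a rational $\alpha>0$. Consider the pairs $(F,\beta)$ such that $F$ is a layer with data $(1+\beta)F_0$, $\Ma=1$, $\alpha\le\alpha_0(\M)$ and $F-\M\in X_\alpha$. Restrict $\mathcal G$ to sonic Maxwellians, which depend on four parameters. As in Step 1, its zero set is a manifold near each such pair. The index of $\pi$ is now $4-5=-1$, so $\pi$ has no regular points. By the Sard--Smale theorem its image is meager.

Take the union over countably many charts and over all rational $\alpha$. We conclude that a residual set of $\beta$ admits no fast layer. Theorem \ref{Thm-Sonic} gives (2).

{\bf Step 4. The barrier.} Let $\beta$ lie in all the residual sets above. By (1), each layer with $\Ma>1$ is isolated. By separability there are at most countably many. An accumulation point of such layers would have $\Ma=1$, and this is excluded by (2) and Theorem \ref{Thm-Sonic}. Finally, a continuous path through an isolated point is constant. This proves (3). \qed

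\section{The Carleman estimate: Proof of Lemma \ref{Lmm-Carleman}}\label{Sec-Carleman}

With $\theta$ from Lemma \ref{Lmm-reg}, define
\[
p(x)=\exp\Big(-\int_0^x(1+\theta)\,\d s\Big)\,,\qquad\phi(x)=\int_0^xp\,\d s\,,\qquad n(x)=\frac{\nu(x,v)}{p(x)|v_3|}\,.
\]
On $[0,\ell]$ we have $c\le p\le1$. The choice of $p$ compensates for the variation of $\nu$, simultaneously for all $v$. More precisely, for some $C_1\ge1$,
\begin{equation}\label{n}
c/\mu\le n\le C_1/\mu\,,\qquad n'\ge n\ge c/\mu\,.
\end{equation}
Let $Y=e^{-\lambda\phi}y$ and $S=e^{-\lambda\phi}(-v_3y'+\nu y)$. Then
\[
Y'+bY=-S/v_3\,,\qquad b=p\,\big(\lambda-\operatorname{sgn}(v_3)\,n\big)\,,\qquad Y(0)=Y(\ell)=0\,.
\]
Since $|v_3|=\mu\jv$, it suffices to prove that
\[
\sup|Y|\le\Lambda\,\sup|S|/|v_3|\qquad\text{with}\qquad\Lambda\le C\lambda^{-1/4}\mu^{1/4}\,.
\]

\underline{\em Case 1. $v_3<0$, or $\lambda\mu\ge2C_1$.} By \eqref{n}, $b\ge c(\lambda+1/\mu)$. Integrating forward from $0$, we obtain
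\[
\Lambda\le\frac C{\lambda+1/\mu}\le C\lambda^{-1/4}\mu^{3/4}\,.
\]

\underline{\em Case 2. $v_3>0$ and $\lambda\mu<2C_1$.} Let $x_*$ be the point where $n=\lambda$. If there is none, put $x_*=0$ when $n>\lambda$, and $x_*=\ell$ when $n<\lambda$. By \eqref{n},
\[
b\ge\frac c\mu(x_*-x)\ \text{ for }x<x_*\,,\qquad b\le-\frac c\mu(x-x_*)\ \text{ for }x>x_*\,.
\]
For $x\le x_*$ we integrate forward from $0$. For $x\ge x_*$ we integrate backward from $\ell$. In both cases the propagator from $s$ to $x$ equals
\[
\exp\Big(-\Big|\int_s^xb\Big|\Big)\le e^{-c(x-s)^2/(2\mu)}\,.
\]
Hence $\Lambda\le C\mu^{1/2}\le C\lambda^{-1/4}\mu^{1/4}$, because $\mu<2C_1/\lambda$. \qed

\begin{thebibliography}{99}

\bibitem{AN} L. Arkeryd and A. Nouri, On the Milne problem and the hydrodynamic limit for a steady Boltzmann equation model. \emph{J. Stat. Phys.} \textbf{99} (2000), 993--1019.

\bibitem{AC} M. D. Arthur and C. Cercignani, Non-existence of a steady rarefied supersonic flow in a half-space. \emph{Z. Angew. Math. Phys.} \textbf{31} (1980), 634--645.

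\bibitem{BCN} C. Bardos, R. E. Caflisch and B. Nicolaenko, The Milne and Kramers problems for the Boltzmann equation of a hard sphere gas. \emph{Comm. Pure Appl. Math.} \textbf{39} (1986), 323--352.

\bibitem{BGS} C. Bardos, F. Golse and Y. Sone, Half-space problems for the Boltzmann equation: a survey. \emph{J. Stat. Phys.} \textbf{124} (2006), 275--300.

\bibitem{BBW} N. Bernhoff, S. Brull and E. Wadbro, The half-space problem of evaporation and condensation for polyatomic gases and entropy inequalities. \emph{Nonlinearity} \textbf{39} (2026), 015032.

\bibitem{BG} N. Bernhoff and F. Golse, On the boundary layer equations with phase transition in the kinetic theory of gases. \emph{Arch. Ration. Mech. Anal.} \textbf{240} (2021), 51--98.

\bibitem{BGH} A. V. Bobylev, R. Grzhibovskis and A. Heintz, Entropy inequalities for evaporation/condensation problem in rarefied gas dynamics. \emph{J. Stat. Phys.} \textbf{102} (2001), 1151--1176.

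\bibitem{CIP} C. Cercignani, R. Illner and M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}. Springer, 1994.

\bibitem{CGS} F. Coron, F. Golse and C. Sulem, A classification of well-posed kinetic layer problems. \emph{Comm. Pure Appl. Math.} \textbf{41} (1988), 409--435.

\bibitem{Golse} F. Golse, Analysis of the boundary layer equation in the kinetic theory of gases. \emph{Bull. Inst. Math. Acad. Sin. (N.S.)} \textbf{3} (2008), 211--242.

\bibitem{GMM} M. P. Gualdani, S. Mischler and C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem. \emph{M\'em. Soc. Math. Fr.} \textbf{153} (2017).

\bibitem{JLWY} N. Jiang, Y.-L. Luo, Y. Wu and T. Yang, Knudsen boundary layer equations with incoming boundary condition: full range of cutoff collision kernels and Mach numbers of the far field. arXiv:2501.04035.

\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}. Springer, 1966.

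\bibitem{LY} T.-P. Liu and S.-H. Yu, Invariant manifolds for steady Boltzmann flows and applications. \emph{Arch. Ration. Mech. Anal.} \textbf{209} (2013), 869--997.

\bibitem{Mas} N. B. Maslova, \emph{Nonlinear Evolution Equations: Kinetic Approach}. World Scientific, 1993.

\bibitem{NZ} F. Nazarov and K. Zumbrun, Instantaneous smoothing and exponential decay of solutions for a degenerate evolution equation with application to Boltzmann's equation. arXiv:2203.14862.

\bibitem{Ox} J. C. Oxtoby, \emph{Measure and Category}, 2nd ed. Springer, 1980.

\bibitem{PZ} A. Pogan and K. Zumbrun, Stable manifolds for a class of degenerate evolution equations and exponential decay of kinetic shocks. arXiv:1607.03028.

\bibitem{ST} J.-C. Saut and R. Temam, Generic properties of Navier--Stokes equations: genericity with respect to the boundary values. \emph{Indiana Univ. Math. J.} \textbf{29} (1980), 427--446.

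\bibitem{Smale} S. Smale, An infinite dimensional version of Sard's theorem. \emph{Amer. J. Math.} \textbf{87} (1965), 861--866.

\bibitem{Sone} Y. Sone, \emph{Molecular Gas Dynamics: Theory, Techniques, and Applications}. Birkh\"auser, 2007.

\bibitem{STG} Y. Sone, S. Takata and F. Golse, Notes on the boundary conditions for fluid-dynamic equations on the interface of a gas and its condensed phase. \emph{Phys. Fluids} \textbf{13} (2001), 324--334.

\bibitem{UYY} S. Ukai, T. Yang and S.-H. Yu, Nonlinear boundary layers of the Boltzmann equation: I. Existence. \emph{Comm. Math. Phys.} \textbf{236} (2003), 373--393.

\end{thebibliography}

\end{document}
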